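\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{open}{Open question}
\newcommand{\C}{\mathbb C}\newcommand{\D}{\mathbb D}\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}\renewcommand{\d}{\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}\newcommand{\cZ}{\mathcal Z}\newcommand{\sM}{\mathsf M}
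\newcommand{\ind}{\mathbf 1}\newcommand{\sgn}{\operatorname{sgn}}

\title[Total mass of the Liouville measure]{The total mass of the Liouville measure with zero boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the law of the total mass of the Liouville measure of the zero-boundary Gaussian free field in the unit disc, for every $\gamma\in(0,2]$. Its Laplace transform is a Wronskian of the generalised Mathieu equation. The case $\gamma=2$ identifies, up to a translation, the limit law of the maximum of the discrete Gaussian free field in a disc.

The proof uses a mechanism resembling the one behind the boundary higher equation of motion of Baverez and Wu: the collision of two half-insertions can cancel one bulk insertion. On a loop inside the disc, this cancellation gives a functional equation for the Laplace transform when $\gamma$ is small. We reach all $\gamma$ by proving that the Laplace transform is real-analytic in the coupling.
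\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and background}
The Liouville measure is the Gaussian multiplicative chaos (GMC) \cite{Kah} of the planar Gaussian free field (GFF). In its most basic version \cite{DS}, the field lives in the unit disc and vanishes on the boundary. The subject of this paper is the law of the total mass of that measure.

Several exact formulas for GMC are known. In dimension one, the law of the mass has been computed on the circle \cite{FB,Remy,CN} and on an interval \cite{RZ}. In dimension two, the formulas come from Liouville conformal field theory (CFT), on the sphere \cite{KRV} and on the disc with free boundary conditions \cite{ARS,ARSZ}. These two-dimensional results rest on conformal covariance. The zero boundary condition does not have this symmetry, because a change of coordinates $f$ adds a multiple of $\log|f'|$ to the field. For this boundary condition, one knows which moments are finite \cite{Kah,RV14}, the asymptotics of the upper tail \cite{RV19,Wong}, and bounds on the lower tail \cite{DS}. To our knowledge, the law was not known for any domain or any value of the coupling.

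The same question arises for the discrete GFF. Its centred maximum converges in law by a theorem of Bramson, Ding and Zeitouni \cite{BDZ}. Biskup and Louidor \cite{BL} showed that the limiting distribution function is the Laplace transform of the total mass of the critical Liouville measure with zero boundary conditions. Finding the limit law explicitly is therefore the critical case of our problem.

One step of our argument resembles the proof of the higher equations of motion by Baverez and Wu \cite{BW}. They write a singular state as an integral of correlation functions with extra insertions, integrate by parts, and use fusion estimates to evaluate the contribution of colliding insertions. In the boundary theory, two boundary insertions fuse into the same primary field as one bulk insertion. The two contributions cancel when a quadratic form in the boundary cosmological constants equals $\mu\sin(\pi\frac{\gamma^2}4)$. We arrange a similar cancellation on a loop in the interior of the disc. The loop can then be moved freely, and comparing its two extreme positions gives a functional equation.

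The objects that appear are familiar in physics. The loop is a version of the quantum transfer matrix of Bazhanov, Lukyanov and Zamolodchikov \cite{BLZ1} and of the perturbed defects of Runkel \cite{Run}. The functional equation is Baxter's $TQ$-relation, whose link with differential equations was found by Dorey and Tateo \cite{DT} and developed in \cite{BLZ2}. The Wronskian below was introduced by Al.~Zamolodchikov \cite{Zam}, see also \cite{FG}. Wronskian formulas have been proposed for the amplitudes of other integrable boundary conditions, for instance in \cite{FL}. We are not aware of an earlier statement of \eqref{eq:main}.

\subsection{Main results}
Let $X$ be the GFF in $\D$ with covariance $G(z,w)=\log|\frac{1-z\bar w}{z-w}|$, and let $X_\epsilon$ be its circle average. For $\gamma\in(0,2)$, the Liouville measure is $M_\gamma=\lim_{\epsilon\to0}\epsilon^{\gamma^2/2}e^{\gamma X_\epsilon(z)}\d^2z$. Let $Q=\frac\gamma2+\frac2\gamma$. For $\alpha<Q$ and $\Re\mu\geq0$, set
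\[Z(\mu):=\E\Big[\exp\Big(-\mu\int_\D|z|^{-\gamma\alpha}\,\d M_\gamma(z)\Big)\Big].\]
The total mass corresponds to $\alpha=0$. We use the parameters
\begin{equation}\label{eq:param}
g:=\frac{\gamma^2}4,\qquad k:=\frac\gamma2(Q-\alpha),\qquad\nu:=\frac kg,\qquad u:=\pi\mu\frac{\Gamma(g)}{\Gamma(1-g)}.
\end{equation}
The \emph{generalised Mathieu equation} is
\begin{equation}\label{eq:ode}
\psi''(x)=\Big(e^x+g^2u\,e^{-gx}+\frac{k^2}4\Big)\psi(x).
\end{equation}
For $g,u>0$, it has unique solutions $\psi_\pm$ such that
\[\psi_+(x)\underset{x\to+\infty}\sim K_k(2e^{x/2}),\qquad\psi_-(x)\underset{x\to-\infty}\sim K_\nu(2\sqrt u\,e^{-gx/2}),\]
where $K$ is the Macdonald function. We write $\cW_{g,k}(u):=\psi_+\psi_-'-\psi_+'\psi_-$ for their Wronskian.

\subsubsection{The subcritical measure}
\begin{theorem}\label{thm:main}
For all $\gamma\in(0,2)$, $\alpha<Q$ and $\mu>0$,
\begin{equation}\label{eq:main}
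Z(\mu)=\frac{4\,u^{\nu/2}}{\Gamma(1+k)\Gamma(\nu)}\,\cW_{g,k}(u).
\end{equation}
\end{theorem}

Together with Lemma \ref{lem:W}, this gives the small deviations of the mass in Laplace form, with all constants:
\begin{equation}\label{eq:small}
Z(\mu)\underset{\mu\to\infty}\sim\frac{2\pi\sqrt g\,u^{\nu/2}}{\Gamma(1+k)\Gamma(\nu)}\exp\Big(-A_g(g^2u)^{\frac1{2+2g}}\Big),\qquad
A_g:=\frac{\Gamma(-\frac1{2+2g})\Gamma(-\frac g{2+2g})}{2\sqrt\pi\,(1+g)}.
\end{equation}

\begin{remark}
The Wronskian is even in $k$. The values of the right-hand side of \eqref{eq:main} at $\alpha$ and $2Q-\alpha$ therefore have ratio $-u^\nu\frac{\Gamma(-k)\Gamma(-\nu)}{\Gamma(k)\Gamma(\nu)}$. This is the Liouville reflection coefficient \cite{KRV}. It is not used in the proof, so it is an independent check of the formula.
\end{remark}

\subsubsection{The critical measure and the discrete GFF}
Let $M'=\lim_{\epsilon\to0}(2\log\frac1\epsilon-X_\epsilon)\epsilon^2e^{2X_\epsilon}\d^2z$ be the critical Liouville measure. Let $h_N$ be the discrete GFF on $\{x\in\Z^2:\mathrm{dist}_\infty(x/N,\D^c)>1/N\}$, whose covariance is the Green function of the simple random walk killed outside this set. Put $m_N=\sqrt{2/\pi}\,(2\log N-\frac34\log\log N)$. For $(g,k)=(1,2)$, a shift of $x$ turns \eqref{eq:ode} into the modified Mathieu equation $\psi''=(2\sqrt u\cosh x+1)\psi$.

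\begin{theorem}\label{thm:crit}
\leavevmode
\begin{enumerate}[label={\arabic*.}]
\item For all $\mu>0$, we have $\E[e^{-\mu M'(\D)}]=\pi\mu\,\cW_{1,2}(\pi\mu/2)$.
\item There is a constant $c>0$ such that, for all $t\in\R$,
\[\lim_{N\to\infty}\P(\max h_N\leq m_N+t)=2u\,\cW_{1,2}(u),\qquad u=c\,e^{-\sqrt{2\pi}\,t}.\]
\end{enumerate}
\end{theorem}
The constant $c$ comes from the lattice and only translates the law. We do not compute it.

\subsection{Outline and open questions}
The proof of Theorem \ref{thm:main} has four steps.
\begin{enumerate}[label={\arabic*.}]
\item For small $\gamma$, we move a loop from the boundary to the centre and obtain a $TQ$-relation for $Z$ (Section \ref{sec:loop}). Collisions of more than two insertions are controlled by fusion estimates (Section \ref{sec:fusion}).
\item By comparing poles in $k$, we identify the coefficient of this relation with a Stokes multiplier of \eqref{eq:ode} (Section \ref{sec:T}).
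\item We show that $Z$ has no zeros in the right half-plane. This singles out the Wronskian among the solutions of the relation (Section \ref{sec:zeros}).
\item We prove that $Z$ is real-analytic in $\gamma\in(0,2)$ (Section \ref{sec:analytic}).
\end{enumerate}

\begin{open}[Other domains]
A simply connected domain corresponds to non-constant boundary values in the disc. Can the Laplace transform be computed in that case, for instance for the square?
\end{open}
\begin{open}[The variable $x$]
Only the Wronskian has a probabilistic meaning in our proof. Are the solutions $\psi_\pm(x)$ themselves observables of the field?
\end{open}

\section{Small coupling}\label{sec:small}
In this section we prove Theorem \ref{thm:main} for $\alpha\leq0$ and $g\leq g_0$, where $g_0\leq\frac18$ is an absolute constant. Unless stated otherwise, $0<g\leq g_0$, $k\geq1$ and $\mu>0$. We put $q:=e^{2\pi ig}$.

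\subsection{Setup and background}
We use the coordinate $w=x+iy$ on the half-cylinder $\{x\in\R/2\pi\Z,\ y>0\}$, with $z=e^{iw}$. Let $S(w)$ be the principal value of $\log(2\sin\frac w2)$ for $0<x<2\pi$, extended periodically. Then $S(-w)=S(w)$, $S(\bar w)=\overline{S(w)}$, and
\[G(w,w')=\Re\big(S(w-\bar w')-S(w-w')\big).\]
We can write $X(w)=(Y(w)-Y(\bar w))/\sqrt2$, where $Y$ is the GFF modulo constants on the full cylinder, with covariance $-\Re S(w-w')$.

Let $M$ be the Liouville measure in the coordinate $w$, and let $N(\d w)=e^{-2ky}M(\d w)$. The mean of $N$ has density $\omega(y)=e^{-2ky}(2\sinh y)^{2g}$, and $Z(\mu)=\E[e^{-\mu N(1)}]$. For $\Phi\in L^1(\omega)$ with $\Re\Phi\geq0$, set $\cE(\Phi):=\E[e^{-\mu N(\Phi)}]$. With $\Phi_t=(1-t)\Phi_0+t\Phi_1$, the Girsanov transform gives
\begin{equation}\label{eq:deriv}
\cE(\Phi_1)-\cE(\Phi_0)=-\mu\int_0^1\!\!\int(\Phi_1-\Phi_0)(w)\,\cE\big(\Phi_te^{4gG(w,\cdot)}\big)\,\omega(y)\,\d^2w\,\d t.
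\end{equation}
In particular, $\cE$ is Lipschitz for the norm of $L^1(\omega)$.

The next lemma is used in both sections. The field $X$ is extended by $0$ outside its domain.

\begin{lemma}\label{lem:gauss}
Let $B_1,\dots,B_n$ be discs of radii $r_i\leq C_0$. The constants below depend only on $C_0$ and $p$.
\begin{enumerate}[label={\arabic*.}]
\item Suppose that, for each $r$, no point lies in more than $C_0$ discs with $r_i\in[r,2r]$. Let $\Delta_i$ be the difference of the averages of $X$ (or $Y$) on two circles in $\bar B_i$ of radii at least $r_i/C_0$. Then $\operatorname{Var}(\sum a_i\Delta_i)\leq Cn$ whenever $|a_i|\leq1$, and $\E[e^{p\sum|\Delta_i|}]\leq C^n$.
\item Suppose that the discs are disjoint. Let $O_i$ be the supremum over $\frac12B_i$ of the distance between the harmonic part of $X$ in $B_i$ and the average of $X$ on $\partial B_i$. Then $\E[e^{p\sum O_i}]\leq C^n$.
\end{enumerate}
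\end{lemma}
\begin{proof}
By the Poincar\'e and trace inequalities, $|\Delta_i(f)|\leq Cr_i^{-1}\int_{B_i}|\nabla f|$ for smooth $f$. At each point, $\sum r_i^{-1}\ind_{B_i}$ is at most a constant times its largest term, so its square has integral at most $Cn$. Hence $\sum|\Delta_i(f)|\leq C\sqrt n\|\nabla f\|_2$, which is the variance bound. The exponential moment follows by summing over the $2^n$ choices of signs.

For the second item, local estimates for harmonic functions (up to the boundary of the domain, where they vanish) give $O_i(f)\leq C\|\nabla f\|_{L^2(B_i)}$. With the mean value inequality, they also give $\E[O_i]\leq C$. So $\sum O_i$ is a seminorm with mean at most $Cn$ and Cameron--Martin Lipschitz constant at most $C\sqrt n$. Gaussian concentration concludes.
\end{proof}

\subsection{The loop and the functional equation}\label{sec:loop}
For $m\geq0$, let
\[H_m:=\sum_{\sigma=\pm1}\int_{0<x_1<\dots<x_{2m}<2\pi}e^{i\sigma k(\pi+x_1-x_2+\dots-x_{2m})}\prod_{i<j}\Big(2\sin\frac{x_j-x_i}2\Big)^{-2g(-1)^{j-i}}\d x.\]
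By Ptolemy's identity, the interaction between two pairs $(x_{2i-1},x_{2i})$ is at most $1$. The product is thus at most $4^{gm}$, and
\[T(\mu)=\sum_{m\geq0}t_m\mu^m:=\sum_{m\geq0}H_m\,(-\mu\sin\pi g)^m\]
is entire. The coefficients $t_m$ are even entire functions of $k$, of exponential type.

\begin{proposition}\label{prop:TQ}
We have $e^{-i\pi k}Z(q\mu)+e^{i\pi k}Z(q^{-1}\mu)=T(\mu)Z(\mu)$.
\end{proposition}

The two sides are the values of one observable at heights $0$ and $\infty$, which we now define. A \emph{configuration} consists of the following data:
\begin{itemize}
\item an even number of sites $0<x_1<\dots<x_L<2\pi$;
\item a sign $\sigma$, which gives the sites the alternating charges $\epsilon_j=(-1)^{j-1}\sigma$;
\item signs $\eta_j$, with $\eta_j=1$ whenever $\epsilon_j=1$.
\end{itemize}
A site is \emph{reflected} if $\eta_j=-1$. The configuration has \emph{type} $(m,n)$ if $n$ sites are reflected and $L=2(m+n)$. We write $\sigma(x):=\sigma(-1)^{\#\{j:x_j<x\}}$. Given a height $h\geq0$, put $\zeta_j=x_j+i\eta_jh$ and
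\begin{align*}
\cK&:=\exp\Big(i\pi k\sigma+ik\sum_j\epsilon_j\zeta_j-2g\sum_{i<j}\epsilon_i\epsilon_jS(\zeta_j-\zeta_i)\Big),\\
\Phi(w)&:=\exp\Big(-2g\sum_j\epsilon_j\big(S(w-\zeta_j)-S(\bar w-\zeta_j)\big)-2\pi ig\,\sigma(x)\ind_{y>h}\Big).
\end{align*}
Let $P_t$ be the Poisson semigroup of the circle. The distributional derivative of $x\mapsto\Im S(x+it)$ is $\pi\sgn(t)(\delta_0-P_{|t|}\delta_0)$, and that of $\sigma(\cdot)$ is $-2\sum\epsilon_j\delta_{x_j}$. It follows that
\begin{equation}\label{eq:Phi}
\log\Phi(w)=2g\sum_j\epsilon_j\eta_jG(w,x_j+ih)-i\pi g\big(P_{y+h}\sigma+\sgn(y-h)P_{|y-h|}\sigma\big)(x).
\end{equation}
Thus $\Phi$ is smooth off the loop $\{y=h\}$, and $|\arg\Phi|\leq2\pi g$ whatever the number of sites. We can therefore define
\[\cF:=\cK\,\cE(\Phi).\]
Let $\cT_{m,n}(h)$ be the integral of $\cF$ over the positions, summed over all signs of type $(m,n)$.

We next describe a collision. Let $h>0$. Insert two more sites near a point $x$, the negative one being reflected, and let both tend to $x$. The left one has charge $\sigma(x)$. Put $w=x+ih$, and let $\Phi^-(w)$ be the limit of $\Phi$ from below. The factor $\cK$ is multiplied in the limit by
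\[e^{-2kh}\cdot(2\sinh h)^{2g}e^{-i\pi g\sigma(x)}\cdot\Phi^-(w),\]
and the new function $\Phi$ converges in $L^1(\omega)$ to $\Phi e^{4gG(w,\cdot)}$. So $\cF$ converges to
\begin{equation}\label{eq:star}
\cF^*(x):=e^{-i\pi g\sigma(x)}\,\omega(h)\,\Phi^-(w)\,\cK\,\cE\big(\Phi e^{4gG(w,\cdot)}\big).
\end{equation}
In other words, the pair has fused into one bulk $\gamma$-insertion.

\begin{proposition}\label{prop:fusion}
There are absolute constants $g_0,C$ and functions $\Theta_L$ of the positions with the following properties. For $h>0$ and every configuration with $L\geq2$ sites, $n$ of them reflected,
\[|\cF|\leq C_{k,\mu}\,C^L\mu^{-n}\,e^{-h\ind_{n>0}}\,\Theta_L.\]
The same bound holds for $\cF^*$, with the fused pair counted as one reflected site. Moreover $\int\Theta_L\leq C^L$, and the integral of $\Theta_L$ over the set where two of the $L$ cyclic gaps are smaller than $\delta$ is $o(\delta)$.
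\end{proposition}

We prove this in Section \ref{sec:fusion}. Granting it for now, we move the loop.

\begin{proof}[Proof of Proposition \ref{prop:TQ}]
\emph{The bulk term.} The vector field $\cL:=\partial_h-i\sum_j\eta_j\partial_{x_j}$ annihilates holomorphic functions of the $\zeta_j$. Hence $\cL\cK=0$, and $\cL\Phi=0$ off the loop. The jump of $\Phi$ across the loop gives
\[\cL\Phi=(1-e^{-2\pi ig\sigma(x)})\,\Phi^-\delta_{y=h}=2i\sin(\pi g)\,\sigma(x)e^{-i\pi g\sigma(x)}\,\Phi^-\delta_{y=h}.\]
Near a site, $\Phi$ is $O(|w-x_j-ih|^{-2g})$ and its derivatives off the loop are $O(|w-x_j-ih|^{-1-2g})$, which is integrable. The factor $\cE(\cdots)$ in \eqref{eq:deriv} is bounded by $1$ and is continuous in $w$ and in the parameters. Therefore $\cF$ is $C^1$ where the sites are distinct and $h>0$, and
\[\cL\cF=-2i\mu\sin(\pi g)\int_0^{2\pi}\sigma(x)\cF^*(x)\,\d x.\]
Let $\cB_{m,n}(h)$ be $\int\sigma(x)\cF^*(x)\d x$, integrated and summed over the configurations of type $(m,n)$. Put $\cB_{m,-1}=0$.

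\emph{The collision term.} We have $\partial_h\cF=\cL\cF+i\sum_j\eta_j\partial_{x_j}\cF$, and we integrate the last sum by parts. To do so, insert a cyclically symmetric cutoff of the gaps which vanishes when two gaps are below $\delta$, equals $1$ unless two gaps are below $2\delta$, and has gradient $O(1/\delta)$. By Proposition \ref{prop:fusion}, the error it creates vanishes as $\delta\to0$. Only the open faces of the simplex remain.

The faces $x_1=0$ and $x_L=2\pi$ cancel after summing over the signs, since $\cF$ is invariant under $(x_1,\dots,x_L;\sigma)\mapsto(x_2,\dots,x_L,x_1+2\pi;-\sigma)$. The face $x_j=x_{j+1}$ has coefficient $i(\eta_j-\eta_{j+1})$. This is $0$ if neither site is reflected, and $2i\epsilon_j$ otherwise. In the latter case $\cF$ equals \eqref{eq:star} on the face, for a configuration of type $(m,n-1)$ with $\sigma(x)=\epsilon_j$. We obtain
\[\cT_{m,n}'=-2i\mu\sin(\pi g)\,\cB_{m,n}+2i\,\cB_{m,n-1}.\]

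\emph{The cancellation.} Give each reflected site the weight $\kappa:=\mu\sin(\pi g)$. By Proposition \ref{prop:fusion}, $\kappa^n\cT_{m,n}$ and $\kappa^n\cB_{m,n}$ are $O((C\sin\pi g)^n)$ for fixed $m$, uniformly in $h$. If $g_0$ is small enough, the sum over $n$ converges and its derivative telescopes. So $\sum_n\kappa^n\cT_{m,n}(h)$ does not depend on $h$.

\emph{The two limits.} As $h\to\infty$, the terms with $n\geq1$ vanish by Proposition \ref{prop:fusion}. For $n=0$, the factor $\cK$ is the integrand of $H_m$. Since $\sum\epsilon_j=0$, we have $\Phi\to1$ pointwise and $|\Phi|\leq C(1+\sum_j|w-\zeta_j|^{-2g})$ for $h\geq1$, at fixed positions. Hence $\cE(\Phi)\to Z(\mu)$, and the limit is $H_mZ(\mu)$.

At $h=0$, the value of $\cF$ does not depend on the $\eta_j$. By dominated convergence, $\cT_{m,n}(h)\to\binom{m+n}nU_{m+n}$ as $h\to0$, where $U_l:=\cT_{l,0}(0)=O(C^l/(2l)!)$. Thus
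\[H_mZ(\mu)=\sum_{n\geq0}\binom{m+n}n\kappa^nU_{m+n}.\]
Multiply by $(-\kappa)^m$ and sum over $m$. The right-hand side becomes $\sum_l(\kappa-\kappa)^lU_l=U_0$, and $U_0=e^{i\pi k}Z(q^{-1}\mu)+e^{-i\pi k}Z(q\mu)$.
\end{proof}

\subsection{Fusion estimates}\label{sec:fusion}
The factor $\cK$ alone is not integrable when many reflected sites collide. The Liouville potential restores integrability by screening the excess charge. This is the freezing seen in the fusion estimates of \cite{BW}, but here we need constants that grow only exponentially with the number of sites.

\begin{proof}[Proof of Proposition \ref{prop:fusion}]
We treat $\cF$ and $\cF^*$ together. Let $n_j=1$ if site $j$ is reflected, and $n_j=0$ otherwise. Let $e_j=1$ for an ordinary site. For the fused pair, set $\epsilon_j=0$, $n_j=1$ and $e_j=2$. Let $d_j$, $j\in\Z/L\Z$, be the gap after site $j$. Put $v_j=\log_2(2\pi/d_j)$ and
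\[V_1:=\sum_j(v_j-v_{j-1})_+,\qquad V_2:=\sum_j(v_j\wedge v_{j+1}-v_{j-1})_+,\qquad\Theta_L:=2^{-\frac9{10}(V_1+V_2)}\prod_jd_j^{-1}.\]

\emph{Integrals of $\Theta_L$.} We have $2V_1=\sum|v_j-v_{j-1}|$. The largest gap lies in $[2\pi/L,2\pi]$. Treat it as the dependent variable and integrate the other gaps one after another. This gives $\int2^{-V_1/10}\prod d_j^{-1}\leq C^L$.

For $v>\min v_j$, call a \emph{run} a maximal string of consecutive gaps with $v_j\geq v$. Then $V_1$ is the integral over $v$ of the number of runs, and $V_2$ is that of the number of runs with at least two gaps. Hence $V_1+V_2\geq v_i+v_j-2\log_2L$ for $i\neq j$. The set where two gaps are below $\delta$ therefore contributes $O(\delta^{8/5})$.

\emph{Choice of a grid.} Consider the dyadic arcs $I$ of the circle cut at a base point, and write $\ell_I$ for their lengths. Let $v_j'\leq v_j$ be the generation of the smallest arc containing gap $j$, with $v'_j=0$ for the gap containing the base point. For a uniform base point, $v_j-v_j'$ has bounded mean. We fix a base point with $\sum(v_j-v'_j)\leq CL$. Applying the description by runs to $(v_j')$ shows that $V_1+O(L)$ arcs contain at least two sites, and $V_2+O(L)$ arcs contain at least three.

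Let $s(I)$ be the number of sites in $I$, and let $\epsilon(I),n(I),e(I)$ be the sums of $\epsilon_j,n_j,e_j$ over them. Since the charges alternate,
\begin{equation}\label{eq:alt}
|\epsilon(I)|\leq1,\qquad e(I)\geq2n(I)-1,\qquad s(I)\geq e(I)-1.
\end{equation}
Put $\tilde n(I)=n(I)\wedge3$ and $\delta_I=\tilde n(I')+\tilde n(I'')-\tilde n(I)\in\{0,1,2,3\}$, where $I',I''$ are the halves of $I$. Then $\delta_I=0$ unless both halves contain a site, which happens for fewer than $L$ arcs. Also $\sum_{J\subset I}\delta_J=n(I)-\tilde n(I)$.

\emph{Screening.} Let $B_I$ be the disc of radius $\ell_I/4$ centred at height $h+\ell_I$ above the midpoint of $I$, and let $\theta_I$ be the uniform law on $\partial B_I$. Let $\theta_j$ be the uniform law on the circle of radius $r_j=(d_{j-1}\wedge d_j)/8$ around $x_j+ih$. The discs bounded by these circles and the $B_I$ with $\delta_I>0$ are pairwise disjoint. A bar denotes reflection in the real axis. Set $\rho=\sum_j(\epsilon_j\theta_j+n_j(\theta_j-\bar\theta_j))$. Since $\Re\Phi\geq\frac12|\Phi|$, the Cameron--Martin theorem gives
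\[|\cF|\leq e^{-2khn}\prod_jr_j^{ge_j}\;\E\Big[e^{\sqrt{2g}\,Y(\rho)}\prod_{\delta_I>0}e^{-\frac\mu2N(B_I)}\Big].\]
For the fused pair we used $\operatorname{Var}Y(\theta_j-\bar\theta_j)\geq2\log(2\sinh(h)/r_j)$, which holds because $\Re S$ is subharmonic.

Write $M(B_I)=\ell_I^{2+2g}e^{\gamma X(\theta_I)}\xi_I$ and apply $e^{-t}\leq6t^{-\delta_I}$ to each factor. We have $N(B_I)\geq e^{-2kh-4k\ell_I}M(B_I)$. The lengths of these arcs add up to at most $2\pi(1+\log_2L)$, so $\prod e^{4k\ell_I\delta_I}\leq C_k2^L$. With $\rho'=\rho-\sum\delta_I(\theta_I-\bar\theta_I)$, we get
\begin{equation}\label{eq:screened}
|\cF|\leq C_{k,\mu}C^L\mu^{-n}e^{-2kh(n\wedge3)}\prod_jr_j^{ge_j}\prod_I\ell_I^{-(2+2g)\delta_I}\;\E\Big[e^{\sqrt{2g}\,Y(\rho')}\prod_I\xi_I^{-\delta_I}\Big].
\end{equation}

By the Markov property, $\xi_I\geq ce^{-\gamma O_I}\xi'_I$, where the $\xi_I'$ are independent copies of $M_\gamma(\frac12\D)$. Their negative moments are finite \cite{RV14}, uniformly in $g\leq\frac18$ by Kahane's inequality. Lemma \ref{lem:gauss} then gives $\E[\prod\xi_I^{-2\delta_I}]\leq C^L$.

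To bound the variance of $Y(\rho')$, let $I_j$ be the largest arc containing $x_j$ of length at most $r_j$. At most $V_1+CL$ arcs contain some $I_j$. Write $\hat I$ for the parent of $I$. By telescoping, $\rho'$ is the sum of:
\begin{itemize}
\item the measures $\epsilon(I)\vartheta+\tilde n(I)(\vartheta-\bar\vartheta)$ with $\vartheta=\theta_I-\theta_{\hat I}$, over the proper arcs containing some $I_j$;
\item the measures $\epsilon_j\vartheta+n_j(\vartheta-\bar\vartheta)$ with $\vartheta=\theta_j-\theta_{I_j}$;
\item the measure $(n\wedge3)(\theta_I-\bar\theta_I)$, where $I$ is the whole circle.
\end{itemize}
All coefficients are bounded by \eqref{eq:alt}. Hence $\operatorname{Var}Y(\rho')\leq C(V_1+L+h\ind_{n>0})$ by Lemma \ref{lem:gauss}. By the Cauchy--Schwarz inequality, the expectation in \eqref{eq:screened} is at most $C^Le^{Cg(V_1+h\ind_{n>0})}$.

\emph{Power counting.} Each of $r_j$ and $d_j$ is at most $2\pi$ times one factor $\frac12$ for each proper arc with $s(I)\geq2$ which contains the site or the gap. Therefore
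\[\prod_jd_jr_j^{ge_j}\prod_I\ell_I^{-(2+2g)\delta_I}\leq C^L\prod2^{-\lambda(I)},\qquad\lambda(I):=s(I)-1+ge(I)-(2+2g)(n(I)-\tilde n(I)),\]
where the last product runs over these arcs. If $n(I)\leq3$, then $\lambda(I)\geq s(I)-1$. If $n(I)>3$, then $\lambda(I)\geq3$ by \eqref{eq:alt}. So the product is at most $C^L2^{-V_1-V_2}$. Inserting these bounds in \eqref{eq:screened} proves the claim when $g_0$ is small and $k\geq1$.
\end{proof}

\subsection{Poles in $k$ and the value of $T$}\label{sec:T}
Let $T^*(\mu)=\sum t^*_n\mu^n$ be the Stokes multiplier of Lemma \ref{lem:stokes}, evaluated at $\Lambda=g^2u=\pi\mu g\frac{\Gamma(1+g)}{\Gamma(1-g)}$.

\begin{proposition}\label{prop:T}
We have $T=T^*$.
\end{proposition}
\begin{proof}
Each of $t_n$ and $t_n^*$ is holomorphic in $g$ in a neighbourhood of $[0,1)$. So it is enough to prove $t_n=t_n^*$ for negative $g$ close to $0$, where the range may depend on $n$. Let
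\[c_n:=\frac{(-1)^n}{n!}\int\prod_{i<j}e^{4gG(w_i,w_j)}\prod_{i=1}^n\omega(y_i)\,\d^2w_i,\qquad\text{so that}\qquad c_1=-\pi\frac{\Gamma(1+2g)\Gamma(k-g)}{\Gamma(1+k+g)}.\]
For $k\geq1$, this is holomorphic in $g$ near $0$. For small $g>0$, it is the $n$-th Taylor coefficient of $Z$ at $0$. Proposition \ref{prop:TQ} then gives
\begin{equation}\label{eq:rec}
4\sin(\pi ng)\sin\big(\pi(k-ng)\big)\,c_n=\sum_{m=1}^nt_mc_{n-m}.
\end{equation}
By analytic continuation, \eqref{eq:rec} holds for small $g<0$, and then for all $\Re k>0$. For $g<0$ we have $e^{4gG}\leq1$, so $|c_n(k)|\leq|c_1(\Re k)|^n$.

Let $c_n^*$ be the coefficient of $\mu^n$ in the function $J$ of Lemma \ref{lem:jost}. By that lemma, $(c^*_n,t^*_n)$ also satisfies \eqref{eq:rec}. The lemma also shows that $c_1^*=c_1$, which is what fixes the constant in the definition of $u$. Hence $t_1^*=t_1$.

Let $n\geq2$ and $|ng|<\frac12$, and suppose the coefficients agree at orders below $n$. Subtract the two recursions and use the reflection formula for $\Gamma$. We find
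\[R(k):=(c_n-c_n^*)\frac{\Gamma(1+ng+k)}{\Gamma(k-ng)}=\frac{t_n-t_n^*}{4\pi\sin(\pi ng)}\,\Gamma(1+ng+k)\,\Gamma(1+ng-k).\]
The first expression has no poles in $\Re k>0$. The second is even and has no poles in $|\Re k|\leq\frac12$. So $R$ is entire. It grows polynomially in $|\Re k|\geq\frac12$ and has finite order in the remaining strip. By the Phragm\'en--Lindel\"of principle, it is a polynomial. For real $k\to\infty$, both $c_n$ and $c_n^*$ are $O(k^{-n(1+2g)})$, so $R(k)=O(k^{1-n})$. Hence $R=0$.
\end{proof}

\subsection{Absence of zeros and the formula at small coupling}\label{sec:zeros}
A solution of the $TQ$-relation can be multiplied by any entire function of $\mu^{1/g}$. The next lemma removes this freedom. Its proof uses Langevin dynamics with a complex parameter, an idea of Parisi \cite{Par}.

\begin{lemma}\label{lem:zeros}
If $\alpha\leq0$, then $Z$ does not vanish in $\Re\mu>0$.
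\end{lemma}
\begin{proof}
The Liouville measures of the discrete GFF converge in law to $M_\gamma$ \cite[Section 5]{RV14}. Their mean densities are bounded, so no mass escapes to the boundary. By Hurwitz's theorem, it is enough to treat $Z(\mu)=\E[\exp(-\mu\sum_ia_ie^{\phi_i})]$, where $a_i\geq0$ and $\phi$ is a centred Gaussian vector whose inverse covariance $A$ has non-positive off-diagonal entries and non-negative row sums.

Let $\theta=\arg\mu\in[0,\frac\pi2)$; the case $\theta\leq0$ is conjugate. With a real Brownian motion $B$, consider
\[\d\phi_i=-\big((A\phi)_i+\mu a_ie^{\phi_i}\big)\d t+\sqrt2\,\d B_i,\qquad\phi(0)=0.\]
The vector $v=\Im\phi+\theta$ solves $\dot v_i=-\sum_jA_{ij}(v_j-\theta)-|\mu|a_ie^{\Re\phi_i}\sin v_i$. On the cube $\{0\leq v_j\leq\theta\text{ for all }j\}$, the signs of $A$ give $\dot v_i\leq0$ when $v_i=\theta$, and $\dot v_i\geq0$ when $v_i=0$. So $v$ stays in the cube, and $\Re(\mu e^{\phi_i})\geq0$.

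Since $e^{-tA}$ has non-negative entries, $\Re\phi$ is bounded above by the solution for $\mu=0$. Hence $\phi$ exists for all times, and $\mu\mapsto\E[\phi(t)]$ is holomorphic in $\Re\mu>0$, with imaginary part bounded by $\frac\pi2$. For $\mu>0$ the potential is uniformly convex, so $\E[\phi(t)]$ converges to the mean $\langle\phi\rangle_\mu$ of the invariant measure. By the theorems of Montel and Vitali, $\langle\phi\rangle_\mu$ extends holomorphically to the half-plane. Gaussian integration by parts gives $\mu Z'/Z=\sum_i(A\langle\phi\rangle_\mu)_i$. So $Z'/Z$ has no poles.
\end{proof}

\begin{proof}[Proof of \eqref{eq:main} for $g\leq g_0$ and $\alpha\leq0$]
View $f:=u^{-\nu/2}Z$ and $\cW:=\cW_{g,k}$ as functions of $s=\log u$ in the strip $|\Im s|<\frac\pi2$. By Propositions \ref{prop:TQ} and \ref{prop:T} and Lemma \ref{lem:W}, both solve
\[f(s+2\pi ig)+f(s-2\pi ig)=T^*f(s).\]
Hence $f(s+i\pi g)\cW(s-i\pi g)-f(s-i\pi g)\cW(s+i\pi g)$ has period $2\pi ig$, and defines a holomorphic function of $\zeta=e^{s/g}\in\C\setminus\{0\}$. By Lemma \ref{lem:W} and $|Z|\leq1$, this function has at most a pole at $0$ and decays faster than any power at $\infty$. It is therefore zero.

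It follows that $\cW/f$ is periodic too. By Lemmas \ref{lem:zeros} and \ref{lem:W}, it is an entire function of $\zeta$ without zeros, equal to $\frac14\Gamma(1+k)\Gamma(\nu)$ at $\zeta=0$. The function $-\log|Z|$ is positive and harmonic in the half-plane, so it is $O(|\mu|)$ at infinity in the sector $|\arg\mu|\leq\pi g$, by Harnack's inequality. Thus $\cW/f$ has order at most $g<1$ in $\zeta$. An entire function of order less than $1$ without zeros is constant.
\end{proof}

\section{Analytic continuation in the coupling}\label{sec:analytic}
The measure $M_\gamma$ is almost surely analytic in $\gamma$, see for instance \cite{Jego}. This does not directly give the analyticity of the Laplace transform, because $e^{-M_\gamma(\D)}$ is no longer bounded when $\gamma$ is complex. We bound derivatives at real parameters instead. In this section we return to the disc, and we keep from Section \ref{sec:small} only Lemma \ref{lem:gauss} and the final result.

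\subsection{Setup and proof of the main results}
Fix $a\geq0$ and $\mu>0$, and let $\varrho(z)=1-|z|^2$. For $\tau=\gamma^2\in(0,4)$ and $\beta>0$, set
\[\sM:=\mu|z|^a\varrho^{\beta-\tau/2}M_\gamma,\qquad\cZ(\tau,\beta):=\E[e^{-\sM(\D)}].\]
The mean of $\sM$ has density $\omega:=\mu|z|^a\varrho^\beta$, which does not depend on $\tau$. We write $\langle f,f'\rangle=\frac1{2\pi}\int\nabla f\cdot\nabla f'$ for the Cameron--Martin product and $\|f\|$ for its norm.

\begin{proposition}\label{prop:analytic}
Each point $(\tau_0,\tau_0/2)$ with $\tau_0\in(0,4)$ has a neighbourhood in which, for all $n\geq1$,
\[|\partial_\beta^n\cZ|\leq C^nn!\qquad\text{and}\qquad|\partial_\tau^n\cZ|\leq C^nn!.\]
\end{proposition}

The main results follow quickly from this.

\begin{proof}[Proof of Theorem \ref{thm:main}]
A function of two variables whose pure derivatives satisfy such bounds uniformly on a rectangle is jointly real-analytic \cite{Bro}. So $\cZ(\tau,\tau/2)$ is real-analytic on $(0,4)$. It equals $Z(\mu)$ for $\gamma\alpha=-a$, that is for $k=1+g+\frac a2$. The right-hand side of \eqref{eq:main} is analytic along the same curve by Lemma \ref{lem:W}, and the two sides agree for $g\leq g_0$. This proves \eqref{eq:main} for all $\gamma$ and all $\alpha\leq0$.

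It remains to see that $Z$ is real-analytic in $\alpha<Q$. We follow \cite[Theorem 6.1]{KRV}. The function $Z_t=\E[\exp(\alpha X_{e^{-t}}(0)-\frac{\alpha^2}2t-\mu M_\gamma(|z|>e^{-t}))]$ is entire in $\alpha$, and it converges to $Z$ for real $\alpha<Q$. The Cameron--Martin theorem and the bound $1-e^{-x}\leq x^p$, $p\in(0,1)$, give
\[|Z_{t+1}-Z_t|\leq C\exp\Big(t\Big(\tfrac12(\Im\alpha)^2-p\gamma(Q-\Re\alpha)+\tfrac12p^2\gamma^2\Big)\Big).\]
Taking $p$ small, we see that the convergence is uniform in a complex neighbourhood of each $\alpha<Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
By \cite[Theorem 1.1]{APS}, $M_\gamma(\D)/(2-\gamma)\to2M'(\D)$ in probability as $\gamma\to2$. Apply \eqref{eq:main} with $\alpha=0$ and with $\mu/(4-2\gamma)$ in place of $\mu$. Then $g\to1$, $k\to2$, $\nu\to2$ and $u\to\pi\mu/2$. This gives the first item.

By \cite[Theorems 2.1 and 2.9]{BL}, the limit in the second item is $\E[\exp(-c'e^{-\sqrt{2\pi}t}M_\infty(\D))]$ for some $c'>0$, where $M_\infty$ is the critical measure in the Seneta--Heyde normalisation. This measure is a constant multiple of $M'$ \cite{DRSV,Pow}.
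\end{proof}

\subsection{Derivatives in $\beta$}
Let $\mathsf L=-\log\varrho$ and $\cE(f)=\E[e^{-\sM(f)}]$, so that $\cZ(\tau,\beta-t)=\cE(e^{t\mathsf L})$. The function $\mathsf L$ is not a Cameron--Martin shift. We expand in the number of insertions, and only shift the field where the insertions already present make it large.

\begin{proof}[Proof of the first bound in Proposition \ref{prop:analytic}]
Given points $z_1,z_2,\dots$ and numbers $1=s_0\geq s_1\geq\dots\geq0$, set
\[U_m=\sum_{i\leq m}G(z_i,\cdot),\qquad\Omega_m=\{16U_m<\mathsf L\},\qquad f_m=\sum_{i=1}^ms_i\ind_{\Omega_{i-1}\setminus\Omega_i}.\]
For small real $t$, let $E_m=\cE(e^{t\mathsf L+\tau U_m}(f_m+s_m\ind_{\Omega_m}))$, so that $E_0=\cZ(\tau,\beta-t)$. Differentiating in the coefficient of $\ind_{\Omega_m}$ and using the Girsanov transform, we get
\[E_m=\cE(e^{t\mathsf L+\tau U_m}f_m)-\int_0^{s_m}\!\!\int_{\Omega_m}(\omega e^{t\mathsf L+\tau U_m})(z_{m+1})\,E_{m+1}\,\d^2z_{m+1}\,\d s_{m+1}.\]
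On $\Omega_m$ we have $e^{\tau U_m}\leq\varrho^{-1/4}$. The remainder after $m$ iterations is thus at most $C^m/m!$, and
\begin{equation}\label{eq:series}
\cZ(\tau,\beta-t)=\sum_{m\geq0}(-1)^m\int\prod_{i=1}^m\big(\ind_{\Omega_{i-1}}\omega e^{t\mathsf L+\tau U_{i-1}}\big)(z_i)\;\cE(e^{t\mathsf L+\tau U_m}f_m)\,\d z\,\d s.
\end{equation}
Where $f_m\neq0$, the function $\mathsf L$ equals $V:=\mathsf L\wedge16U_m\in H^1_0(\D)$. So the last factor in \eqref{eq:series} is
\[\E\Big[\exp\Big(\frac t\gamma\langle X,V\rangle-\frac{t^2}{2\tau}\|V\|^2-\sM(e^{\tau U_m}f_m)\Big)\Big].\]
This is entire in $t$ and bounded by $e^{|t|^2\|V\|^2/2\tau}$. Since $V=16U_m-(16U_m-\mathsf L)_+$ and $\Delta\mathsf L=4\varrho^{-2}$, integration by parts gives
\[\|V\|^2=16\sum_i\mathsf L(z_i)+\frac2\pi\int(16U_m-\mathsf L)_+\,\varrho^{-2}\,\d^2z.\]
The set $\{\mathsf L\leq1\}$ contributes at most $Cm$ to the integral. Elsewhere, $(16U_m-\mathsf L)_+\leq\sum_i(16G(z_i,\cdot)-\frac1m)_+$. By M\"obius invariance, each of these terms has integral at most $C\log(m+1)$ against $\varrho^{-2}\d^2z$.

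Hence, for $t$ in a small complex disc, the $m$-th term of \eqref{eq:series} is holomorphic and bounded by $\frac1{m!}(\mu\int\varrho^{-1/2})^m(m+1)^{m/2}$. The disc is locally uniform in $(\tau,\beta)$. The series converges, and Cauchy's estimates conclude.
\end{proof}

\subsection{Derivatives in $\tau$}
We localise each derivative in position and scale, in the manner of a phase cell expansion \cite{GJ}. Some of the pieces are computed directly, and the others are integrated by parts.

For $t\in\Z_{\geq0}$, let $(\chi_R)$ be a smooth partition of unity indexed by the dyadic squares $R$ of side $\ell_R=2^{-t}$. We take the $\chi_R$ to be rescaled translates of one function, supported in $2R$. We keep the squares for which $2R$ meets $\D$, choose $z_R\in2R\cap\D$, and put $D_R=B(z_R,4\ell_R)$.

Fix a smooth even function $d>0$ on $\C$ with $d(v)=|v|^2$ for $|v|\geq\frac12$. Let $G^{-1}=0$ and
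\[G^t(z,w)=\frac12\log\Big(1+\frac{4^t\varrho(z)\varrho(w)}{d(2^t(z-w))}\Big),\qquad G_R(z,w)=\frac{\chi_R(z)+\chi_R(w)}2\,(G^t-G^{t-1})(z,w).\]
Then $G=\sum_RG_R$. The kernel $G_R$ is supported in $D_R^2$ and vanishes when either variable lies on $\partial\D$. Its derivatives of order $j$ are $O(\ell_R^{-j})$ on $\bar\D^2$.

Let $\mathcal P$ be the span of the functionals $e^{-\sM(\D)}\int f\,\d\sM^{\otimes l}$, with $l\geq0$ and $f\in C(\bar\D^l)$. For $F\in\mathcal P$, let $F''$ be the second derivative with respect to the measure, and set
\[\cD_RF:=\frac12\iint G_R(z,w)F''(z,w)\,\sM(\d z)\sM(\d w).\]
These operators preserve $\mathcal P$ and commute. Kahane's interpolation formula reads
\begin{equation}\label{eq:kahane}
\partial_\tau\E[F]=\sum_R\E[\cD_RF].
\end{equation}
To justify it, increase $\tau$ by multiplying $\sM$ with the Wick exponential of an independent mollified GFF, for which the formula is Gaussian integration by parts. We have $|F''|\leq Ce^{-\sM(\D)/2}$. For $p>1$ close to $1$, the multifractal bound $\E[\sM(D_R)^p]\leq C\ell_R^{2+c}$ holds with $c>0$, uniformly in the mollification \cite{RV14}. So the region $|z-w|\leq2^{-t}$ contributes $O(t2^{-ct})$, and the mollification can be removed.

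\begin{lemma}\label{lem:ibp}
Let $s>1$. For $F\in\mathcal P$ and integers $n_R\geq0$ with sum $n$,
\[\Big|\E\Big[\prod_R\cD_R^{n_R}F\Big]\Big|\leq C^n\Big(\prod_Rn_R!\Big)\|F\|_{L^s}.\]
\end{lemma}
\begin{proof}
Shifting $X$ by $f$ multiplies $\sM$ by $e^{\gamma f}$. So $\cD_R$ is $\frac1{2\tau}$ times the second derivative in $X$ along $G_R$, minus $\frac1{2\gamma}$ times the first derivative along $f_R(z):=G_R(z,z)$. By Gaussian integration by parts, the expectation is $\E[F\,\mathsf H]\prod n_R!$, where $\mathsf H$ is the coefficient of $\prod b_R^{n_R}$ in the Wick exponential of
\[\frac1{2\tau}{:}\langle X,\mathsf KX\rangle{:}-\frac1{2\gamma}\langle X,f\rangle,\qquad\mathsf K=\sum b_RG_R,\quad f=\sum b_Rf_R.\]
The sums run over the squares with $n_R>0$, and $\mathsf K$ acts on $H^1_0(\D)$.

Call $\psi$ a bump at $R$ if it is supported in $D_R$, vanishes on $\partial\D$, and satisfies $|\nabla^j\psi|\leq\ell_R^{-j}$ for $j\leq2$. For $\ell_{R'}\leq\ell_R$, integration by parts gives $|\langle\psi_R,\psi_{R'}\rangle|\leq C(\ell_{R'}/\ell_R)^2$, and this product vanishes if the supports are disjoint. By Schur's test with weights $\ell_R$, the Gram matrix of any family $(\psi_R)$ of bumps is bounded on $\ell^2$.

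Now $G_R$ maps a function $\varphi$ to a bump at $R$ times a number of size at most $C\sup_{\psi_R}|\langle\psi_R,\varphi\rangle|$. Also, the Hilbert--Schmidt product of $G_R$ and $G_{R'}$ is $O((\ell_{R'}/\ell_R)^4)$. If $|b_R|\leq b$ for all $R$, we deduce
\[\|\mathsf K\|_{\mathrm{op}}\leq Cb,\qquad\|\mathsf K\|_{\mathrm{HS}}^2+\|f\|^2\leq Cb^2n.\]
The Wick exponentials of $\frac12{:}\langle X,\mathsf KX\rangle{:}$ and of $\langle X,f\rangle$ have squared $L^2$ norms $\det(1-\mathsf K^*\mathsf K)^{-1/2}$ and $e^{\|f\|^2}$. By hypercontractivity \cite{Jan}, any fixed $L^{s'}$ norm of their Wick product is bounded by the product of these norms after dilating $\mathsf K$ and $f$ by a constant. For $b$ small enough, it is thus at most $C^n$. Cauchy's formula on the torus $|b_R|=b$ gives $\|\mathsf H\|_{L^{s'}}\leq(C/b)^n$, and H\"older's inequality concludes.
\end{proof}

A finite family $\cA$ of squares is \emph{separated} if $|z_R-z_{R'}|\geq100(\ell_R\vee\ell_{R'})$ for distinct $R,R'\in\cA$. Number its squares so that each point $z_j$ is as far as possible from the previous ones, and let $\rho_j$ be this distance, with $\rho_1=2$. For any $r<2$, the points with $\rho_j>r$ are $r$-separated, and every $z_i$ is within $r$ of one of them. The set of \emph{nodes} is
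\[\cN(\cA):=\{(j,r):r\in2^\Z,\ \ell_j\leq r<\rho_j\}.\]

\begin{proposition}\label{prop:squares}
There are $s>1$, $c>0$ and $C$ such that, near $(\tau_0,\tau_0/2)$, every separated family of $m$ squares satisfies
\[\Big\|e^{-\sM(\D)}\prod_{R\in\cA}\sM(D_R)^2\Big\|_{L^s}\leq C^m\,2^{-(2+c)|\cN(\cA)|}.\]
\end{proposition}

\begin{proof}[Proof of the second bound in Proposition \ref{prop:analytic}]
By \eqref{eq:kahane},
\[\partial_\tau^n\cZ=\sum_{\sum n_R=n}\frac{n!}{\prod n_R!}\,\E\Big[\prod_R\cD_R^{n_R}e^{-\sM(\D)}\Big].\]
Given $(n_R)$, go through the squares with $n_R>0$ by increasing size, and keep a square if it is separated from those already kept. This produces a separated family $\cA$ with $m\leq n$ squares. Their discs are disjoint, so
\[F:=\prod_{R\in\cA}\cD_R\,e^{-\sM(\D)}=e^{-\sM(\D)}\prod_{R\in\cA}\frac12\iint G_R\,\d\sM\,\d\sM.\]
Apply Lemma \ref{lem:ibp} to $F$ and the remaining operators, and then Proposition \ref{prop:squares}. The term indexed by $(n_R)$ is at most $C^nn!\,2^{-(2+c)N}$, where $N=|\cN(\cA)|$.

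We now count the terms. If $n_R>0$, then $z_R$ is within $100\ell_R$ of some $z_i$ with $\ell_i\leq\ell_R$. This point is within $\ell_R$ of some $z_j$ with $\rho_j>\ell_R$, and $(j,\ell_R)$ is a node by separation. So there are at most $CN$ possible squares, and at most $\binom{CN+n}n$ multi-indices lead to $\cA$.

Next, let $N_j$ be the number of nodes of the form $(j,r)$. For $j\geq2$, attach the top node $(j,r)$ to $(i,r)$, where $z_i$ is the nearest previous point; this is a node by separation. We can rebuild $\cA$ by exploring the nodes from the largest scale down. At each node we record how many indices are attached to it. For each such index $j$ we record $N_j$ and the square, for which there are at most $C4^{N_j}$ choices. So there are at most $C^m\binom{N+m}m^24^N$ families with given $m$ and $N$.

Since $\binom{N+n}n\leq C_\epsilon^n2^{\epsilon N}$ for every $\epsilon>0$, the whole sum is at most $C^nn!\sum_N2^{-cN/2}$.
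\end{proof}

\subsection{Fusion estimates}
\begin{proof}[Proof of Proposition \ref{prop:squares}]
Fix $p\in(1,2]$ with $p\tau_0<4$. The discs $D_j$ of the family are disjoint, so it is enough to bound
\[\Pi:=e^{-\sM(\D)/2}\prod_j(\sM(D_j)\wedge1)^p.\]

\emph{Free nodes.} Call a node $(j,r)$ \emph{free} if $100\ell_j\leq r\leq\frac12$ and no $z_i$ satisfies $r/100\leq|z_i-z_j|\leq100r$. At most $Cm$ nodes are not free. This is clear for the first condition. If the second fails, then $z_i$ is within $r/200$ of some $z_{i'}\neq z_j$ with $\rho_{i'}>r/200$. The later index $l$ among $i'$ and $j$ satisfies $r/200<\rho_l\leq200r$ and $|z_l-z_j|\leq200r$. Each $l$ arises in this way from boundedly many nodes.

The annuli $\{r/2<|z-z_j|<r\}$ of the free nodes are pairwise disjoint. Indeed, let $(j,r)$ and $(i,r')$ be free, with $i\neq j$ and $r'\leq r$. Either $|z_i-z_j|>100r$, or $|z_i-z_j|<r/100$. In the second case $i>j$, so $r'<\rho_i<r/100$. By separation, these annuli also avoid the disjoint discs $2D_j$.

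Let $N_0\geq|\cN(\cA)|-Cm$ be the number of free nodes, and let $\Sigma$ be the sum of $X_{r/2}(z_j)-X_r(z_j)$ over them. By disjointness, $\operatorname{Var}\Sigma\leq N_0\log2$, and $\Sigma$ is independent of the zero-boundary parts of $X$ in the domains $2D_j\cap\D$.

\emph{Telescoping.} Define
\[m_{j,r}:=(|z_j|+r)^a\,(1-|z_j|+r)^{\beta-\tau/2}\,r^{2+\tau/2}\,e^{\gamma X_r(z_j)}.\]
Below, an \emph{error} is a constant times the exponential of a bounded number of terms $\gamma|\Delta_i|$ or $\gamma O_i$, as in Lemma \ref{lem:gauss}, located at the node under consideration.

By the Markov property, $\sM(D_j)$ is at most $m_{j,\ell_j}\xi_j$ times an error, where $\xi_j$ is the normalised mass of $D_j$ for the zero-boundary part. The conformal radius of $2D_j\cap\D$ is at most $C(\varrho\wedge\ell_j)$, so $\xi_j$ is the mass of a GMC with mean density at most $C\ell_j^{-2}$. By Kahane's inequality, its moments of order less than $4/\tau$ are bounded. The $\xi_j$ are independent of each other and of $\Sigma$.

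Next, we write
\[m_{j,\ell_j}\wedge1\leq\prod_{\ell_j<r<\rho_j}\frac{m_{j,r/2}\wedge1}{m_{j,r}\wedge1}.\]
The factor of a node which is not free is bounded by an error. The free nodes form at most $Cm$ maximal strings. A string going from radius $r$ down to radius $r'$ contributes at most
\[\frac{m_{j,r'}}{m_{j,r}}\,(1\vee m_{j,r}).\]
The last factor is absorbed by the potential. In the top annulus of the string, choose a disc $B\subset\D$ whose radius and whose distances to $0$ and to $\partial\D$ are at least a constant times $r$. Then $m_{j,r}/\sM(B)$ is at most $1/\xi_B$ times an error, where the $\xi_B$ are independent copies of $M_\gamma(\frac12\D)$. Moreover,
\[(1\vee m_{j,r})^pe^{-\sM(B)/2}\leq C\big(1\vee m_{j,r}/\sM(B)\big)^p.\]

\emph{Conclusion.} With $\epsilon=|\beta-\tau/2|$, we have shown that
\[\Pi\leq2^{-p(2+\tau/2-\epsilon)N_0}\,e^{p\gamma\Sigma}\prod_j(1\vee\xi_j)^p\cdot\Xi,\]
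where $\Xi$ collects at most $Cm$ errors and the factors $(1\vee\xi_B^{-1})^p$. By Lemma \ref{lem:gauss} and the existence of negative moments, every fixed $L^{s''}$ norm of $\Xi$ is at most $C^m$. Take $1<s<s'$ with $s'p\tau_0<4$. H\"older's inequality and independence give
\[\|\Pi\|_{L^s}\leq C^m\,2^{-\lambda N_0},\qquad\lambda=p\Big(2+\frac\tau2-\epsilon\Big)-\frac{s'p^2\tau}2.\]
At $s'=1$, $\epsilon=0$ and $\tau=\tau_0$, we have $\lambda-2=(p-1)(2-p\tau_0/2)>0$. So $\lambda\geq2+c$ for $s'$ close to $1$ and $(\tau,\beta)$ close to $(\tau_0,\tau_0/2)$.
\end{proof}

\appendix
\section{The generalised Mathieu equation}
We write $\Lambda=g^2u$ in \eqref{eq:ode}, and $q=e^{2\pi ig}$. The functional relations below come from the symmetry argument of Sibuya \cite{Sib}, as in \cite{DT,BLZ2,Zam}.

\begin{lemma}\label{lem:stokes}
The solution $\psi_+(x;\Lambda)$ is holomorphic in $(x,\Lambda,k)\in\C^3$ and $\Re g>-\frac12$. There is a holomorphic function $T^*$ of $(\Lambda,k,g)$ such that
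\begin{equation}\label{eq:stokes}
\psi_+(x+2\pi i;q\Lambda)+\psi_+(x-2\pi i;q^{-1}\Lambda)=T^*\psi_+(x;\Lambda).
\end{equation}
It is even in $k$, and $|T^*|\leq\exp(C_g(1+|k|^2+|\Lambda|))$.
\end{lemma}
\begin{proof}
With $z=2e^{x/2}$ and $\psi=z^{-1/2}\varphi$, the equation becomes
\[\varphi''=\Big(1+\frac{k^2-\frac14+4\Lambda(z/2)^{-2g}}{z^2}\Big)\varphi.\]
The perturbation is integrable at infinity. The Volterra iteration of \cite[Chapter 6]{Olv} gives a unique solution $\varphi\sim\sqrt{\pi/2}\,e^{-z}$, with this asymptotic valid for $|\arg z|<\frac{3\pi}2$. It is holomorphic in the parameters, even in $k$, and obeys the stated bound on compact sets. The two terms on the left of \eqref{eq:stokes} solve the same equation as $\psi_+$. Their leading terms at $+\infty$ cancel, so their sum is a multiple of $\psi_+$. Each has a constant non-zero Wronskian with $\psi_+$, so $T^*$ is a constant times their mutual Wronskian.
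\end{proof}

\begin{lemma}\label{lem:W}
The function $\cW_{g,k}(u)$ is entire in $(\log u,k)$, and jointly analytic with $g>0$. It satisfies $\cW(qu)+\cW(q^{-1}u)=T^*\cW(u)$. If $k>0$, it has no zeros in the sector $|\arg u|\leq\frac\pi2$, and in this sector
\[\cW(u)\underset{u\to0}\sim\tfrac14\Gamma(1+k)\Gamma(\nu)\,u^{-\nu/2},\qquad\cW(u)\underset{u\to\infty}\sim\tfrac{\pi\sqrt g}2\exp\Big(-A_g(g^2u)^{\frac1{2+2g}}\Big).\]
\end{lemma}
\begin{proof}
In the variable $\log u-gx$, the solution $\psi_-$ is the solution $\psi_+$ with parameters $(1/g,\nu,g^{-2}u^{1/g})$ in place of $(g,k,\Lambda)$. This gives the analyticity. It also shows that $\psi_-$ is invariant under $(x,\log u)\mapsto(x+2\pi i,\log u+2\pi ig)$. Taking the Wronskian of \eqref{eq:stokes} with $\psi_-$ gives the functional equation.

If $\cW(u)=0$, then $\psi_+$ decays at both ends, and $\int|\psi_+'|^2+(e^x+\Lambda e^{-gx}+\frac{k^2}4)|\psi_+|^2=0$. The real part of this integral is positive, a contradiction.

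Let $\mathsf k(x)=K_\nu(2\sqrt ue^{-gx/2})$. The ratio $v=\psi_-/\mathsf k$ solves
\[v(x)=1+\int_{-\infty}^x\Big(\int_t^x\frac{\mathsf k(t)^2}{\mathsf k(s)^2}\,\d s\Big)e^tv(t)\,\d t.\]
For $t\leq s$, the ratio $\mathsf k(t)/\mathsf k(s)$ is bounded uniformly in the sector, and it tends to $e^{k(t-s)/2}$ as $u\to0$. By dominated convergence, $u^{\nu/2}\psi_-\to\frac12\Gamma(\nu)\Gamma(1+k)I_k(2e^{x/2})$, where $I_k$ is the modified Bessel function. Also $\psi_+\to K_k(2e^{x/2})$. These two Bessel functions have Wronskian $\frac12$ in $x$, which gives the limit at $0$.

For large $u$, a shift of $x$ turns the potential into $R^2V+\frac{k^2}4$, with $V=e^x+e^{-gx}$ and $R^{2+2g}=g^2u$. The Liouville--Green approximation holds on the whole line with relative error $O(1/|R|)$ \cite[Chapter 6]{Olv}. It gives the second asymptotic, with
\[A_g=2+\frac2g-\int_0^\infty(\sqrt V-e^{x/2})\,\d x-\int_{-\infty}^0(\sqrt V-e^{-gx/2})\,\d x.\]
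This is minus the continuation to $s=-\frac12$ of $\int_\R V^{-s}\d x=\frac1{1+g}B(\frac s{1+g},\frac{gs}{1+g})$, which is the value in \eqref{eq:small}.
\end{proof}

\begin{lemma}\label{lem:jost}
Let $-\frac12<g<0$. There is a function $J(\Lambda)=\sum_{n\geq0}J_n\Lambda^n$, entire in $\Lambda$ and holomorphic in $\Re k>0$, such that
\[e^{-i\pi k}J(q\Lambda)+e^{i\pi k}J(q^{-1}\Lambda)=T^*J(\Lambda),\qquad J_0=1,\qquad J_1=\frac{\Gamma(-g)}{\Gamma(1+g)}\,\frac{\Gamma(1+2g)\Gamma(k-g)}{\Gamma(1+k+g)}.\]
Each $J_n$ grows at most polynomially in $\Re k\geq\frac12$, and $0\leq J_n\leq J_1^n$ for real $k$.
\end{lemma}
\begin{proof}
Let $H=-\partial_x^2+e^x\geq0$ on $L^2(\R)$, and let $\mathsf A_k=e^{-gx/2}(H+\frac{k^2}4)^{-1}e^{-gx/2}$. For $x\leq x'$, the kernel of the resolvent is $2I_k(2e^{x/2})K_k(2e^{x'/2})$. For $k>0$, the operator $\mathsf A_k$ is positive, and its trace is the stated value of $J_1$ by \cite[6.576.5]{GR}. For $\Re k>0$, its trace norm is at most $\operatorname{Tr}(\mathsf A_2)\sup_{E\geq0}|\frac{E+1}{E+k^2/4}|$. So $J(\Lambda):=\det(1+\Lambda\mathsf A_k)$ has the required bounds.

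For $k>0$, iterate the Volterra equation for $\psi_+$ from $+\infty$, with $\Lambda e^{-gx}$ as the perturbation. By the product formula for the determinant of a Green matrix, the Fredholm series of $J$ agrees term by term with the resulting series for $\lim_{x\to-\infty}\psi_+(x)/K_k(2e^{x/2})$. Thus $e^{kx/2}\psi_+(x)\to\frac12\Gamma(k)J(\Lambda)$ as $\Re x\to-\infty$. This holds in every horizontal strip, since the potential tends to $k^2/4$ uniformly there. Taking this limit in \eqref{eq:stokes} gives the functional equation, which extends to $\Re k>0$ by analyticity.
\end{proof}

\end{document}
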